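# The non-commutative Schur theorem without amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bergelson and McCutcheon conjectured that every finite colouring of a sufficiently non-commutative group contains a monochromatic set $\{x,y,xy,yx\}$ with $xy\ne yx$. This was known for amenable groups and was open for the free group of rank two. We prove the conjecture. More precisely, a group has this property if and only if it has no finite-index subgroup with finite commutator subgroup. The main step is a Ramsey theorem for words without repeated letters.

## 1. Introduction

### The problem and previous results

For a group $G$, let $\mathrm{FC}(G)$ be the subgroup of elements with finitely many conjugates. Call $G$ *sufficiently non-commutative* if $[G:\mathrm{FC}(G)]=\infty$.

**Conjecture** (Bergelson–McCutcheon; see [Bo, Conjecture 1.1]). *Every finite colouring of a sufficiently non-commutative group contains a monochromatic set $\{x,y,xy,yx\}$ with $xy\neq yx$.*

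For a finite set $I$ of indices, write $w_I$ for the product of the $w_i$, $i\in I$, in increasing order of index. Put

$$\mathcal P(w_0,\dots,w_k)=\{w_iw_{i+1}\cdots w_j: 1\le i\le j\le k\}\cup\{w_I\,w_0w_1\cdots w_j: 0\le j\le k,\ I\subseteq\{j+1,\dots,k\}\}.$$

Thus $\mathcal P(x,y)=\{x,y,xy,yx\}$. The best previous results are as follows.

* Bergelson and McCutcheon [BM1, BM2] proved the conjecture for amenable groups.
* Sanders [S] proved that every $r$-colouring of a finite group $G$ has at least $c_r|G|^2$ pairs with $\{x,y,xy,yx\}$ monochromatic, where $c_r>0$. Bergelson and Tao [BT] had treated quasirandom groups.
* Bowen [Bo] found many monochromatic patterns $\mathcal P(w_0,\dots,w_k)$, for every $k$, in infinite amenable groups.
* In general groups, the pattern $\{x,xy,yx\}$ was known, with no control on the colour of $y$ (Bergelson–Hindman [BH], Bowen [Bo]).

The October 2026 version of [Bo] records the conjecture as open, in particular for the free group on two generators.

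### New results

**Theorem A.** *For any group $G$ the following are equivalent.*

1. *No finite-index subgroup of $G$ has finite commutator subgroup.*
2. *Every finite colouring of $G$ contains a monochromatic set $\{x,y,xy,yx\}$ with $xy\ne yx$.*
3. *For every $k\ge1$, every finite colouring of $G$ contains a monochromatic pattern $\mathcal P(w_0,\dots,w_k)$ in which all the listed products are distinct.*

If $H$ has finite index in $G$ and $[H,H]$ is finite, then $H\subseteq \mathrm{FC}(G)$. So sufficiently non-commutative groups satisfy (1), and **the conjecture is true**.

A word is *injective* if no letter occurs in it twice. Words are *disjoint* if no two of them share a letter. We deduce Theorem A from the following statement, in which $[N]=\{1,\dots,N\}$.

**Theorem B.** *For all $r,k$ there is $N$ with the following property. For every $r$-colouring of the nonempty injective words over $[N]$, there are disjoint nonempty injective words $w_0,\dots,w_k$ such that $\mathcal P(w_0,\dots,w_k)$ is monochromatic.*

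**Corollary C.** *For every $r$ there are $N$ and $\delta>0$ with the following property. Let $\mu$ be a probability measure on an $r$-coloured countable semigroup. Then for some $p,q\in[N]$, independent elements $x\sim\mu^{*p}$ and $y\sim\mu^{*q}$ make $\{x,y,xy,yx\}$ monochromatic with probability at least $\delta$.*

For the uniform measure on a finite group, this recovers Sanders's theorem, without his explicit bound. In Section 7 we show that Theorem B cannot be extended to products in all orders.

### Method

We use the strategy that Alweiss, Bowen and Sabok [ABS] set out for sums and products. One starts with a colour-focusing argument that ignores the colour of the step $y$. A structure-versus-randomness dichotomy then supplies the information needed to control that colour too.

Bowen [Bo] carried this out in amenable groups. Sections 4 and 5 adapt two of his ideas: reducing to colours that contain many finite product sets, and choosing each step in the colour of the current base point. His argument rests on Poincaré recurrence for an invariant mean, which is not available here.

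We work instead with long random words at widely separated scales. The resulting means are stationary rather than invariant. (Stationary means were used for product sets by Björklund and Fish [BF].) Recurrence can now fail, because multiplying by $y$ changes the beginning or the end of a word. The new ingredients are a dichotomy localised to these two ends and a recurrence theorem, Proposition 4.2, which shows that the ends are the only new obstruction.

### Cited results

For nonempty finite sets of positive integers, write $\beta<\alpha$ if $\max\beta<\min\alpha$. A *block sequence* is a sequence $\gamma_1<\dots<\gamma_n$. Put $\gamma_I=\bigcup_{i\in I}\gamma_i$. Its *block subsequences* are the sequences $(\gamma_{I_1},\dots,\gamma_{I_l})$ with $I_1<\dots<I_l$. Apart from standard analysis, Theorems A and B use two results.

**Finite Milliken–Taylor theorem** [M, T]. *For all $r,l,n$ there is $N$ such that, whenever the block sequences of length $l$ in $[N]$ are $r$-coloured, some block sequence of length $n$ in $[N]$ has all its block subsequences of length $l$ in one colour.* The case $l=1$ is the finite unions theorem.

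**Neumann's theorem** [N]. *A group whose conjugacy classes have bounded finite size has finite commutator subgroup.*

## 2. Random words at separated scales

Let $W=\bigsqcup_{n\ge1}[0,1]^n$ be the semigroup of nonempty words over $[0,1]$. Let $\lambda_n$ be Lebesgue measure on $[0,1]^n$. We give $W$ the measure $\sum_n\lambda_n$ and $W^d$ the product measure. Put $\nu_T=\frac1T\sum_{n\le T}\lambda_n$, and fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$.

For $F\in L^\infty(W^{p+q})$, define $A_pF\in L^\infty(W^q)$ by the iterated weak\* limit

$$A_pF=\lim_{T_p\to\mathcal U}\cdots\lim_{T_1\to\mathcal U}\int F(z_1,\dots,z_p,\,\cdot\,)\,d\nu_{T_1}(z_1)\cdots d\nu_{T_p}(z_p).$$

When $q=0$ this is a number, denoted $m_p(F)$. The limit in $T_1$ is taken first, so each variable is much longer than all later ones.

Let $X_d$ be the Gelfand spectrum of $L^\infty(W^d)$, so that $C(X_d)=L^\infty(W^d)$. Then $m_d$ is a countably additive probability measure on the Baire sets of $X_d$, and $L^\infty(W^d)$ is dense in $L^2(X_d,m_d)$. Each Borel subset of $W^d$ determines a clopen subset of $X_d$, which we denote by the same symbol. On $X_d$, the symbols $\mathbb P,\mathbb E$ and the word "null" refer to $m_d$. Equalities and inclusions there are understood modulo null sets.

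A *substitution* is a tuple $\sigma=(\sigma_1,\dots,\sigma_l)$ of disjoint nonempty injective words in the variables $z_1,\dots,z_d$. It defines a map $W^d\to W^l$ under which preimages of Lebesgue null sets are Lebesgue null. It therefore induces a weak\*-continuous homomorphism $L^\infty(W^l)\to L^\infty(W^d)$ and a continuous map $X_d\to X_l$, compatibly with composition. Let $e_j$ be the least index of a variable in $\sigma_j$. We call $\sigma$ *admissible* if $e_1<\dots<e_l$.

We write a point of $X_d$ formally as $(z_1,\dots,z_d)$, and its image as $(\sigma_1,\dots,\sigma_l)$. For example, $\{(z_3z_1,z_2)\in E\}$ is the preimage of $E\subseteq X_2$ under an admissible substitution $X_3\to X_2$. The space $X_d$ is not a Cartesian power of $X_1$. Conditioning on a list of $q$ variables always means conditioning on the corresponding map $X_d\to X_q$.

Let $B=[0,1]^{\mathbb N}$, with product Lebesgue measure. For $w\in W$, let $\xi(w)\in B$ list its letters from the left and $\eta(w)\in B$ list them from the right, padding with zeros. Each coordinate belongs to $L^\infty(W)$, so we obtain continuous maps $\xi,\eta:X_1\to B$.

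**Lemma 2.1.**

(a) *Admissible substitutions preserve measure.*

(b) *On $X_{p+q}$, the operator $A_p$ is conditional expectation onto the last $q$ variables. Extending it accordingly to $L^2$, we have $A_p(F\circ(\mathrm{id}\times\sigma))=(A_pF)\circ\sigma$ for admissible $\sigma$. The first $p$ variables are independent of the last $q$.*

(c) *On $X_d$, the elements $\xi(z_1),\eta(z_1),\dots,\xi(z_d),\eta(z_d)$ are independent and uniform on $B$. If an injective word $w$ in the variables begins with $z_s$ and ends with $z_t$, then $\xi(w)=\xi(z_s)$ and $\eta(w)=\eta(z_t)$.*

*Proof.* (a) Under $\nu_{T_1}\times\dots\times\nu_{T_d}$ the words $\sigma_j$ are independent, and each is uniform given its length. The law of $\sigma_j$ is within total variation distance $T_{e_j}^{-1}\sum_{i>e_j}T_i$ of $\nu_{T_{e_j}}$. These errors vanish in the iterated limit. Since $e_1<\dots<e_l$, the remaining limits are taken in the order that defines $m_l$.

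(b) The definitions give $m_{p+q}=m_q\circ A_p$ and $A_p(F\Phi)=\Phi A_pF$ for $\Phi\in L^\infty(W^q)$. This is the first assertion. The identity holds on $L^\infty(W^{p+q})$ by weak\* continuity, and extends to $L^2$ by (a). If $F$ depends only on the first $p$ variables, then $A_pF$ is constant, which gives independence.

(c) For each $j$, the words of length less than $2j$ form a null set. Under $\lambda_n$ with $n\ge2j$, the first $j$ and last $j$ letters are independent and uniform. Together with (b), this gives both assertions. ∎

The next lemma replaces invariance. Fix an index $i\in[d]$. For $\mathbf z=(z_1,\dots,z_d)$, let $\mathbf z*v$ be the tuple obtained by replacing $z_i$ with $z_iv$.

**Lemma 2.2.** *Let $F(a,\mathbf z)$ be a bounded real measurable function on $X_{1+d}$.*

(a) *In the variables $(a,\mathbf z,u)$, put $F^\sharp(\mathbf z,u)=\mathbb E[F(ua,\mathbf z)\mid \mathbf z,u]$. Then, in the variables $(\mathbf z,u,u')$,*

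$$F^\sharp(\mathbf z,uu')=F^\sharp(\mathbf z,u).$$

(b) *Let $g$ be a Borel function on $B^2$ with $g(\xi(a),\eta(z_i))=\mathbb E[F\mid\xi(a),\eta(z_i)]$. Then, in the variables $(a,\mathbf z,v,u)$,*

$$\mathbb E[F(ua,\mathbf z*v)\mid v,u]=g(\xi(u),\eta(v)).$$

*Proof.* (a) Both sides have $L^2$ norm $\|F^\sharp\|_2$, by Lemma 2.1(a). By Lemma 2.1(b), their inner product is

$$\mathbb E\big[F(uu'a,\mathbf z)F^\sharp(\mathbf z,u)\big].$$

The substitution $(a,\mathbf z,u,u')\mapsto(u'a,\mathbf z,u)$ is admissible, so this equals $\mathbb E[F(ua,\mathbf z)F^\sharp(\mathbf z,u)]=\|F^\sharp\|_2^2$. Hence the two sides are equal.

(b) Both sides depend $L^2$-continuously on $F$, so assume $F\in L^\infty(W^{1+d})$. The left side is then a function $\Phi(v,u)\in L^\infty(W^2)$. Adding a uniformly random letter at either end changes $\nu_T$ by at most $1/T$ in total variation. Apply this to $a$ and to $z_i$, and pass to the weak\* limits. We obtain, Lebesgue almost everywhere,

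$$\Phi(v,u)=\int_0^1\Phi(v,ut)\,dt=\int_0^1\Phi(tv,u)\,dt.$$

So the functions $f_{p,q}(\xi,\eta)=\Phi(\eta_q\cdots\eta_1,\ \xi_1\cdots\xi_p)$ form a bounded martingale on $B^2$. They converge in $L^2$ to some $f$ as $\min(p,q)\to\infty$.

If $\varphi$ is continuous on $B^2$ and depends on finitely many coordinates, the definition of $m_2$ gives

$$\|\Phi-\varphi(\xi(u),\eta(v))\|_{L^2(m_2)}=\lim_{p,q\to\infty}\|f_{p,q}-\varphi\|_2=\|f-\varphi\|_2.$$

Letting $\varphi\to f$ shows that $\Phi=f(\xi(u),\eta(v))$ on $X_2$. Finally, for bounded Borel $\psi$ on $B^2$, Lemma 2.1(a) and (c) give

$$\int f\psi=\mathbb E\big[F(ua,\mathbf z*v)\,\psi(\xi(ua),\eta(z_iv))\big]=\mathbb E\big[F\,\psi(\xi(a),\eta(z_i))\big]=\int g\psi .$$

Thus $f=g$. ∎

## 3. An intersection lemma

A *system on $[n]$* is a family of events $H(\beta,s)$ in a probability space, indexed by nonempty $\beta\subseteq[n]$ and $\max\beta<s\le n$. For $\beta<\gamma_1<\dots<\gamma_j$, put

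$$K(\beta;\gamma_1,\dots,\gamma_j)=\bigcap_{t=1}^j\ \bigcap_{I\subseteq[t-1]}H(\beta\cup\gamma_I,\min\gamma_t).$$

For $j=0$ this is the whole space. If $\Gamma$ is a block sequence and $\beta<\gamma<\Gamma$, then

$$K(\beta;\gamma,\Gamma)=H(\beta,\min\gamma)\cap K(\beta;\Gamma)\cap K(\beta\cup\gamma;\Gamma).\tag{1}$$

**Lemma 3.1.** *For all $\delta>0$ and $M$ there is $n$ with the following property. In every system on $[n]$ whose events have probability at least $\delta$, some $K(\beta;\gamma_1,\dots,\gamma_M)$ has positive probability.*

*Proof.* Call a system *bad* if its events have probability at least $\delta$ and all the sets $K(\beta;\gamma_1,\dots,\gamma_M)$ are null. Suppose there are bad systems for every $n$. We first make them stationary, in the manner of Furstenberg and Katznelson [FK].

A block sequence $\Gamma=(\gamma_1,\dots,\gamma_l)$ induces a system $H^\Gamma(\beta,s)=H(\gamma_\beta,\min\gamma_s)$ on $[l]$, which is bad if $H$ is. Inducing twice amounts to passing to a block subsequence. The joint law of the indicators of $H^\Gamma$ lies in a finite-dimensional simplex depending only on $l$.

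Partition each simplex into finitely many cells of diameter at most $1/n$. Starting with a sufficiently large bad system, apply the Milliken–Taylor theorem for $l=1,\dots,n$ in turn. This gives a bad system on $[n]$ in which induced systems of equal length have laws within $1/n$ of each other. Take a subsequential limit in distribution as $n\to\infty$. We obtain a bad system $H$ on $\mathbb N$ for which the law of $H^\Gamma$ depends only on the length of $\Gamma$.

For $\beta<\{s\}<\Gamma$ with $\Gamma$ of length $j$, the number

$$\rho_j=\mathbb P\big(H(\beta,s)\cap K(\beta;\Gamma)\big)$$

now depends only on $j$. We show by induction that $\rho_j>0$, which for $j=M$ contradicts badness. We have $\rho_0\ge\delta$.

Suppose $\rho_j>0$. Fix $\beta$ and $\Gamma$ with more than $1/\rho_j$ integers $s$ between them. Two of the corresponding events meet in positive probability. Hence

$$\rho'=\mathbb P\big(H(\beta,s)\cap H(\beta,s')\cap K(\beta;\Gamma)\big)>0,$$

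and this number is the same for all $\beta<\{s\}<\{s'\}<\Gamma$ with $\Gamma$ of length $j$.

Put $\beta_t=\{1,3,\dots,2t-1\}$, and take $\Gamma$ far to the right. Among more than $1/\rho'$ of the events

$$H(\beta_t,2t)\cap H(\beta_t,2t+1)\cap K(\beta_t;\Gamma),$$

two meet in positive probability, say those with indices $t<t'$. The set $\gamma=\beta_{t'}\setminus\beta_t$ has minimum $2t+1$. By (1), the intersection of the two events lies in $H(\beta_t,2t)\cap K(\beta_t;\gamma,\Gamma)$. So $\rho_{j+1}>0$. ∎

## 4. Thin and rich colours

Fix a Borel partition $W=C_1\cup\dots\cup C_r$. It induces a clopen partition of $X_1$.

For a Borel set $U\subseteq B^2$, call $(y_1,\dots,y_n)\in X_n$ a *$U$-tuple* if $(\xi(y_s),\eta(y_t))\in U$ for all $s,t\in[n]$. For Borel $C\subseteq W$, put

$$R_n(U,C)=\{\mathbf y\in X_n:\ \mathbf y\text{ is a $U$-tuple and }y_\alpha\in C\text{ for all nonempty }\alpha\subseteq[n]\}.$$

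Call $C$ *$U$-thin* if $R_n(U,C)$ is null for some $n\geq 1$, and hence for all larger $n$. This property persists when $U$ shrinks.

Fix $U_0\subseteq B^2$ of positive measure for which the number of $U_0$-thin colours is as large as possible. Call the other colours *rich*. By maximality:

> A rich colour is not $U$-thin for any $U\subseteq U_0$ of positive measure.

This is our dichotomy. We show that thin colours can be avoided, and that rich colours supply recurrence.

Call a subset of $X_{1+d}$, in variables $(a,\mathbf z)$, *tame* if it belongs to the $\sigma$-algebra generated by $\xi(a)$ and $\mathbf z$.

**Lemma 4.1.** *There are $L\ge1$ and a non-null tame set $Z_0\subseteq X_{1+L}$ such that for almost every $(a,x_1,\dots,x_L)\in Z_0$:*

(i) *$(\xi(a),\eta(x_i))\in U_0$ for every $i\in[L]$;*

(ii) *for some nonempty $\alpha\subseteq[L]$, the product $ax_\alpha$ has a rich colour.*

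*Proof.* Let $D$ be the union of the $U_0$-thin colours. We claim that $D$ is $U_0$-thin. Choose $n$ with $R_n(U_0,C_c)$ null for every thin colour $C_c$. By the finite unions theorem and Lemma 2.1(c), for large $n'$ the set $R_{n'}(U_0,D)$ is covered by the events

$$(y_{\gamma_1},\dots,y_{\gamma_n})\in R_n(U_0,C_c),$$

where $C_c$ is thin and $\gamma_1<\dots<\gamma_n$ lie in $[n']$. These finitely many events are null by Lemma 2.1(a), proving the claim.

Let $L\ge1$ be least with $R_L(U_0,D)$ null. Let $V\subseteq X_L$ be the set of $U_0$-tuples $\mathbf y$ with $y_\alpha\in D$ for all nonempty $\alpha\subseteq\{2,\dots,L\}$. We show that $V$ is non-null.

This is clear if $L=1$, so let $L\ge2$. The event $(y_2,\dots,y_L)\in R_{L-1}(U_0,D)$ is non-null by minimality. Write $\xi^s=\xi(y_s)$ and $\eta^s=\eta(y_s)$. We use a consequence of Fubini's theorem: almost surely, if a uniform random point lies in a random set independent of it, then that set has positive measure. On our event, the set

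$$S=\{\xi:(\xi,\eta^t)\in U_0\text{ for }2\le t\le L\}$$

contains $\xi^2$, so it almost surely has positive measure. If also $\xi^1\in S$, then

$$S'=\{\eta:(\xi^s,\eta)\in U_0\text{ for }1\le s\le L\}$$

contains $\eta^2$, so it too almost surely has positive measure. Since $\xi^1$, $\eta^1$ and $(y_2,\dots,y_L)$ are independent, with positive probability our event holds together with $\xi^1\in S$ and $\eta^1\in S'$. Thus $V$ is non-null.

Put $Z_0=\{(ax_1,x_2,\dots,x_L)\in V\}$. It is non-null by Lemma 2.1(a). It is tame and satisfies (i), because $\xi(ax_1)=\xi(a)$ and $\eta(ax_1)=\eta(x_1)$. Where (ii) fails, $(ax_1,x_2,\dots,x_L)$ lies in $R_L(U_0,D)$, and this is a null event. ∎

**Proposition 4.2** (Recurrence). *Let $E\subseteq Z\subseteq X_{1+d}$, with $E$ non-null and $Z$ tame. Let $i\in[d]$, and suppose that $(\xi(a),\eta(z_i))\in U_0$ on $E$. Let $C$ be a rich colour. Then the set of $(a,\mathbf z,y)\in X_{d+2}$ with*

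$$y\in C,\qquad(a,\mathbf z)\in E,\qquad(ya,\mathbf z)\in E,\qquad(a,\mathbf z*y)\in Z$$

*is non-null.*

*Proof.* Let $F=1_E$, and take $F^\sharp$ and $g$ from Lemma 2.2. Since $\int_{U_0}g=\mathbb P(E)>0$, there is $\delta>0$ such that $U=U_0\cap\{g\ge2\delta\}$ has positive measure. Fix $M>1/\delta$, and take $n$ from Lemma 3.1.

Work in the variables $(a,\mathbf z,\mathbf y)$, where $\mathbf y=(y_1,\dots,y_n)$. The event $R=\{\mathbf y\in R_n(U,C)\}$ is non-null because $C$ is rich. For nonempty $\beta<\alpha$ in $[n]$, put

$$E(\beta,\alpha)=\{(y_\alpha a,\mathbf z*y_\beta)\in E\},\qquad Z(\beta,\alpha)=\{(y_\alpha a,\mathbf z*y_\beta)\in Z\}.$$

For $s>\max\beta$, put $h(\beta,s)=F^\sharp(\mathbf z*y_\beta,y_s)$. Lemmas 2.1 and 2.2 give

$$\mathbb P(E(\beta,\alpha)\mid\mathbf z,\mathbf y)=h(\beta,\min\alpha),\tag{2}$$

$$\mathbb P(E(\beta,\alpha)\mid\mathbf y)=g\big(\xi(y_{\min\alpha}),\eta(y_{\max\beta})\big).\tag{3}$$

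Let $H(\beta,s)=\{h(\beta,s)\ge\delta\}$. Since $Z$ is tame and $\xi(y_\alpha a)=\xi(y_\alpha)$, the event $Z(\beta,\alpha)$ is $(\mathbf z,\mathbf y)$-measurable. It contains $E(\beta,\alpha)$, so the left side of (2) vanishes outside it. Therefore

$$H(\beta,\min\alpha)\subseteq Z(\beta,\alpha).\tag{4}$$

By (2) and (3), the $[0,1]$-valued function $h(\beta,s)$ has mean at least $2\delta$ on $R$. So $\mathbb P(H(\beta,s)\mid R)\ge\delta$. Lemma 3.1, applied to $\mathbb P(\,\cdot\mid R)$, gives $\beta<\gamma_1<\dots<\gamma_M$ such that

$$\Omega=R\cap K(\beta;\gamma_1,\dots,\gamma_M)$$

is non-null.

Put $\alpha_t=\gamma_t\cup\dots\cup\gamma_M$. The event $\Omega$ is $(\mathbf z,\mathbf y)$-measurable and lies in each $H(\beta,\min\gamma_t)$. So (2) gives $\mathbb P(E(\beta,\alpha_t)\mid\Omega)\ge\delta$ for all $t\in[M]$. As $M\delta>1$, there are $s<t$ for which

$$\Omega'=\Omega\cap E(\beta,\alpha_s)\cap E(\beta,\alpha_t)$$

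is non-null. Let $\gamma=\gamma_s\cup\dots\cup\gamma_{t-1}$, and set

$$a'=y_{\alpha_t}a,\qquad\mathbf z'=\mathbf z*y_\beta,\qquad y'=y_\gamma.$$

On $\Omega'$ we have $y'\in C$, $(a',\mathbf z')\in E$ and $(y'a',\mathbf z')\in E$. Also $\Omega\subseteq H(\beta\cup\gamma,\min\gamma_t)$, so (4) gives $(a',\mathbf z'*y')\in Z$. The substitution $(a,\mathbf z,\mathbf y)\mapsto(a',\mathbf z',y')$ is admissible, and the proposition follows. ∎

## 5. Colour focusing and the proof of Theorem B

**Proposition 5.1.** *For every finite Borel colouring of $W$ and every $k$, there are disjoint injective words $w_0,\dots,w_k\in W$ with $\mathcal P(w_0,\dots,w_k)$ monochromatic.*

*Proof.* Take $L$ and $Z_0$ from Lemma 4.1. For $s=1,2,\dots$ we will choose a nonempty set $\alpha_s\subseteq[L]$ and a rich colour $C_{c_s}$. Put $i_s=\max\alpha_s$.

At stage $n$ the variables are $(a,x_1,\dots,x_L,y_1,\dots,y_n)$. Define the formal words

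$$x_i^{(n)}=x_i\prod_{\substack{t\le n\\ i_t=i}}y_t,\qquad p_s^{(n)}=\prod_{\substack{s\le t\le n\\ i_t=i_s}}y_t,\qquad q_s=a\prod_{i\in\alpha_s}x_i^{(s-1)},$$

with all products in increasing order. Thus step $s$ appends $y_s$ to the $i_s$-th word, and $q_s$ is the base point at that step. Let

$$Z_n=\big\{(a,x_1^{(n)},\dots,x_L^{(n)})\in Z_0,\ \text{ and }\ p_s^{(n)}\in C_{c_s}\text{ for all }s\le n\big\}.$$

This set is tame. We construct non-null sets $E_n\subseteq Z_n$ on which

$$p_s^{(t)}\in C_{c_s}\qquad(1\le s\le t\le n),\tag{5}$$

$$y_Iq_s\in C_{c_s}\qquad(1\le s\le n,\ I\subseteq\{s,\dots,n\}).\tag{6}$$

**The construction.** Start with $E_0=Z_0$. Suppose $E_n$ is given, and let $\mathbf z$ list all its variables other than $a$. The substitution $(a,x_1^{(n)},\dots,x_L^{(n)})$ is admissible. So by Lemma 4.1(ii) we can choose $\alpha_{n+1}$ and a rich colour $C_{c_{n+1}}$ such that

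$$E'=E_n\cap\{q_{n+1}\in C_{c_{n+1}}\}$$

is non-null.

Let $z$ be the last variable in the word $x_{i_{n+1}}^{(n)}$. By Lemmas 4.1(i) and 2.1(c), we have $(\xi(a),\eta(z))\in U_0$ on $E'$. Apply Proposition 4.2 to $E'\subseteq Z_n$, with $z$ as the distinguished coordinate. The set $E_{n+1}$ defined by

$$y_{n+1}\in C_{c_{n+1}},\qquad(a,\mathbf z)\in E',\qquad(y_{n+1}a,\mathbf z)\in E',\qquad(a,\mathbf z*y_{n+1})\in Z_n$$

is non-null.

Replacing $z$ by $zy_{n+1}$ turns each $x_i^{(n)}$ into $x_i^{(n+1)}$ and each $p_s^{(n)}$ into $p_s^{(n+1)}$. So the first and fourth conditions give $E_{n+1}\subseteq Z_{n+1}$, and together with the second they give (5). For (6), use the second condition when $n+1\notin I$ and the third when $n+1\in I$. This completes the construction.

**Finding the pattern.** Let $i$ be the least value that $i_s$ takes infinitely often. Then $i_t\ge i$ for all large $t$. Choose $s_0<\dots<s_k$ such that:

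* all the pairs $(\alpha_{s_j},c_{s_j})$ equal one pair $(\alpha,c)$ with $\max\alpha=i$;
* $i_t\ge i$ for every $t\ge s_0$.

Put

$$w_0=q_{s_0},\qquad w_j=p_{s_{j-1}}^{(s_j-1)}\quad(1\le j\le k).$$

These are disjoint nonempty injective words in the variables. From step $s_0$ onward, the only word indexed by $\alpha$ that changes is the last one. Hence

$$w_0w_1\cdots w_j=q_{s_j},\qquad w_lw_{l+1}\cdots w_j=p_{s_{l-1}}^{(s_j-1)}\quad(1\le l\le j).$$

Moreover, if $I\subseteq\{j+1,\dots,k\}$, then $w_I=y_{I'}$ for some $I'\subseteq\{s_j,\dots,s_k\}$. By (5) and (6), we have $\mathcal P(w_0,\dots,w_k)\subseteq C_c$ on the non-null set $E_{s_k}$.

This last condition defines a Borel subset of $W^{1+L+s_k}$ whose associated clopen set is non-null. The Borel set therefore has positive Lebesgue measure, so it contains a point in which all letters are distinct. ∎

*Proof of Theorem B.* Suppose the theorem fails for $r,k$. By compactness, there is an $r$-colouring $\chi$ of the nonempty injective words over $\mathbb N$ with no monochromatic pattern of the required kind.

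Give an injective word $w\in W$ with letters $t_1<\dots<t_n$ the colour

$$\lim_{j_1\to\mathcal U}\cdots\lim_{j_n\to\mathcal U}\chi(w\text{ with each }t_i\text{ replaced by }j_i).$$

Give all other words colour $1$. The colour depends only on the order pattern of the letters, so this colouring is Borel.

Take $w_0,\dots,w_k$ from Proposition 5.1, and let $t_1<\dots<t_n$ be all their letters. For each word of the pattern, the replacement $t_i\mapsto j_i$ preserves its colour for a set of increasing tuples belonging to the ultrafilter $\mathcal U^{\otimes n}$. A tuple in the intersection of these finitely many sets gives a $\chi$-monochromatic pattern, a contradiction. ∎

*Proof of Corollary C.* Take $N$ from Theorem B with $k=1$, and substitute independent $\mu$-random elements for the $N$ letters. Let $Q$ be the number of ordered pairs of disjoint nonempty injective words over $[N]$. For every outcome, some pair gives a monochromatic pattern. Hence one fixed pair does so with probability at least $1/Q$. Take $p,q$ to be its lengths. ∎

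## 6. Proof of Theorem A

It remains to evaluate words in $G$ without collisions. In the next two lemmas, assume that $G$ satisfies condition (1) of Theorem A.

Let $\Delta_M$ be the set of elements with at most $M$ conjugates. It is closed under conjugation and inversion, and $\Delta_M\Delta_{M'}\subseteq\Delta_{MM'}$. Call a set *small* if it is covered by finitely many sets, each a left translate of some $\Delta_M$ or a left coset of an infinite-index subgroup. A right coset is a left coset of a conjugate subgroup, so the side of a coset does not matter.

**Lemma 6.1.** *No coset of a finite-index subgroup is small.*

*Proof.* Otherwise $G$ itself is small. We use Neumann's covering argument. Choose a cover of $G$ involving as few distinct infinite-index subgroups as possible. If $H$ is one of them, then some left coset of $H$ is not listed, and so it is covered by the listed sets that are not left cosets of $H$. By translating these sets we can eliminate $H$ from the cover, contradicting minimality.

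Thus $G=F\Delta_M$ for some finite $F$ and some $M$. The subgroup $\mathrm{FC}(G)$ contains $\Delta_M$, so it has finite index and equals $(F\cap\mathrm{FC}(G))\Delta_M$. It therefore lies in some $\Delta_{M'}$. By Neumann's theorem its commutator subgroup is finite, contradicting (1). ∎

**Lemma 6.2.** *For all $N$ and $M$ there are $g_1,\dots,g_N\in G$ such that, on substituting $g_i$ for the letter $i$:*

* *distinct injective words over $[N]$, including the empty word, have distinct values;*
* *every nonempty injective word has value outside $\Delta_M$.*

*Proof.* We induct on $N$, for all $M$ at once. The case $N=0$ is trivial. Let $t$ be the number of pairs of injective words over $[N+1]$. Put $b_0=1$ and $b_{j+1}=2tb_j^2$. Choose $g_1,\dots,g_N$ for the parameter $\max(M,b_t)$. We seek $g=g_{N+1}$. Below, $u,v,u',v'$ denote words over $[N]$ and also their values.

Each condition $ugv\in\Delta_M$ defines a small set of $g$. An equality between two words, exactly one of which contains $g$, defines a singleton, which is small.

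It remains to avoid equalities $ugv=u'gv'$ between distinct injective words. Such an equality says that

$$g^{-1}(u'^{-1}u)g=v'v^{-1}.$$

Its solution set is empty or a coset of the centraliser of $u'^{-1}u$. Suppose the identity is a solution. Then $uv=u'v'$ in $G$, and hence as words. So one of $u,u'$ is a proper prefix of the other, and $u'^{-1}u$ or its inverse is the value of a nonempty injective word. Thus *a solution set containing the identity has index greater than $b_t$*.

Solution sets of infinite index are small. List those of finite index as $S_1,\dots,S_l$, where $l\le t$. They are left cosets of subgroups $H_1,\dots,H_l$, numbered so that the indices satisfy $d_1\le\dots\le d_l$. Let $j\ge0$ be least such that $j=l$ or

$$d_{j+1}>2t\,d_1\cdots d_j.$$

By minimality, $d_1\cdots d_j\le b_j\le b_t$. So none of $S_1,\dots,S_j$ contains the identity, and $H=H_1\cap\dots\cap H_j$ misses all of them. Here $H=G$ if $j=0$.

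Take a finite-index normal subgroup $G_0$ contained in all the $H_i$, and count in $G/G_0$. The subgroup $H$ has density at least $1/(d_1\cdots d_j)$, while $S_{j+1},\dots,S_l$ have total density at most half of this number. Hence some coset of $G_0$ misses every $S_i$. By Lemma 6.1, this coset contains an element $g$ outside the finitely many small sets above. ∎

*Proof of Theorem A.* **(1) implies (3).** Given $k$ and an $r$-colouring of $G$, take $N$ from Theorem B and $g_1,\dots,g_N$ from Lemma 6.2. Colour each injective word by the colour of its value. Theorem B gives a monochromatic pattern. Its terms are distinct injective words, so their values are distinct.

**(3) implies (2).** Take $k=1$.

**(2) implies (1).** We use a colouring like the one for finite groups in [S]. Suppose $H$ has finite index and $[H,H]$ is finite. Give each left coset other than $H$ its own colour. Colour $H$ with $|[H,H]|$ further colours, injectively on each coset of $[H,H]$.

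Suppose $\{x,y,xy,yx\}$ is monochromatic. Then $xH=xyH$, so $y\in H$, and therefore $x\in H$. Now $xy$ and $yx$ lie in the same coset of $[H,H]$ and have the same colour. So $xy=yx$, and (2) fails. ∎

## 7. Products in all orders

Bergelson and McCutcheon also asked whether a finitely coloured, sufficiently non-commutative group contains $k$ elements whose non-repeating products, in all orders, are distinct and monochromatic (see [Bo, Question 1.2]). We do not answer this question. However, the corresponding extension of Theorem B is false.

**Proposition 7.1.** *There is a $2$-colouring of the nonempty injective words over $\mathbb N$ under which no ten disjoint words have all their non-repeating products, in all orders, of one colour.*

*Proof.* Colour $w=t_1\cdots t_n$ by the parity of

$$\phi(w)=\#\{j<n:\ t_j<t_n\text{ and }t_{j+1}<t_1\}.$$

By the Erdős–Szekeres theorem, any sequence of ten distinct numbers has a monotone subsequence of length four. So among ten disjoint words there are $u_1,\dots,u_4$ whose first letters $f_i$ increase and whose last letters $\ell_i$ are monotone. Let $p_i$ and $q_i$ be the indicators of $\ell_i<\ell_3$ and $f_i<f_2$, respectively. Consider

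$$\phi(u_2u_4u_1u_3)-\phi(u_2u_4u_3)-\phi(u_2u_1u_3)+\phi(u_2u_3).$$

All four words begin with $f_2$ and end with $\ell_3$, so contributions from adjacent letters inside a single $u_i$ cancel. A junction $u_iu_j$ contributes $p_iq_j$. The sum therefore equals $(p_4-p_2)(q_1-q_3)=\pm1$, and the four words cannot have the same colour. ∎
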